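\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathbb D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\be}{\mathbf e}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Riem}{\mathrm{Riem}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\brk}[1]{\langle#1\rangle}

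\begin{document}

\title[Non-uniqueness on Riemannian path spaces]{Non-uniqueness for the continuity equation with \\ Sobolev vector fields on Riemannian path spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the DiPerna-Lions uniqueness theorem, which Ambrosio-Figalli established on the Wiener space, holds on the path space of a compact Riemannian manifold only if the manifold is flat. Over every other compact manifold we construct a time-independent, divergence-free Cameron-Martin vector field, with $\sigma$ derivatives in $L^p$ for all $\sigma<2$ and $p<\infty$, whose continuity equation has a nonzero bounded solution starting from zero. The example carries over to loop spaces.

The mechanism is holonomy. We exhibit functionals of the path whose gradient has size $\sqrt N$, but whose phase is turned by the curvature at the rate $N$. This discrepancy allows a mixing cascade of Depauw type to be completed in finite time at finite Sobolev cost.
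\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a smooth, compact, connected $n$-dimensional Riemannian manifold without boundary, and let $o\in M$. Let $W$ be the space of continuous paths $\gamma:[0,1]\to M$ with $\gamma_0=o$, equipped with the law $\mu$ of Brownian motion. Denote by $U_s:\R^n\to T_{\gamma_s}M$ the stochastic parallel transport of a fixed orthonormal frame at $o$, and by $H$ the Cameron-Martin space of paths $h:[0,1]\to\R^n$ with $h_0=0$ and $|h|_H^2=\int_0^1|\dot h|^2<\infty$. The gradient $DF\in H$ of a \emph{cylindrical} function $F=f(\gamma_{s_1},\dots,\gamma_{s_l})$, $f\in C^\infty(M^l)$, is given by
\[
\brk{DF,h}_H=D_hF:=\sum_i\brk{\nabla_if,U_{s_i}h_{s_i}}.
\]
A \emph{vector field} on $W$ is a measurable map $b:W\to H$, possibly depending on a time $t$. Its \emph{continuity equation} is
\begin{equation}\label{eq:CE}\tag{CE}
\partial_t\rho+\operatorname{div}(\rho\,b)=0,
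\end{equation}
where $-\operatorname{div}$ is the adjoint of $D$ with respect to $\mu$. Further notation is collected in \S\ref{subsec:notation}.

In this paper we determine the manifolds for which one Sobolev derivative of $b$, together with control of its divergence, implies uniqueness for \eqref{eq:CE}. They turn out to be exactly the flat ones.

In Euclidean space this implication is the theorem of DiPerna-Lions \cite{DL}, extended to $BV$ fields by Ambrosio \cite{Am}. Examples of Aizenman \cite{Ai} and Depauw \cite{De} show that some regularity is needed. On the flat Wiener space, quasi-invariant flows were constructed by Cruzeiro \cite{Cr} and Bogachev-Mayer-Wolf \cite{BM} under exponential integrability of $Db$ and of the divergence. The full DiPerna-Lions theory there is due to Ambrosio-Figalli \cite{AF}; see also Fang-Luo \cite{FL}, and Trevisan \cite{Tr} for $BV$ fields. Ambrosio-Trevisan \cite{AT} then developed the theory in metric measure spaces. Their results cover spaces with Ricci curvature bounded below, of finite or infinite dimension.

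Much less is known on $W$ when $M$ is curved. Driver \cite{D92}, Hsu \cite{Hs} and Enchev-Stroock \cite{ES} proved that the constant fields $b=h$ generate quasi-invariant flows. Their arguments use It\^o calculus in the variable $s$, and therefore need the field to be adapted. The question of flows for non-adapted fields, and the obstacles to treating it in this way, are discussed by Aboulalaa \cite[Remark 4.2]{Ab}. As far as we know, it has remained open whether the theorem of \cite{AF} has an analogue on any curved path space.

The proofs in \cite{AF,AT} smooth the solution by a heat semigroup and estimate the commutator of this semigroup with $b$. On $W$ there is a formal reason to doubt such an estimate. By the computations of Cruzeiro-Malliavin \cite{CM} and Driver \cite{D99}, the bracket of two constant fields is in general not $H$-valued. It contains an infinitesimal rotation of the driving Brownian motion, and such a rotation costs two Cameron-Martin derivatives. In this respect $W$ resembles a sub-Riemannian space. (In Heisenberg groups, Ambrosio-Somma-Verzellesi-Vittone \cite{ASVV} obtain renormalization from horizontal Sobolev regularity for the special class of contact fields.) We turn this formal obstruction into a counterexample, in three steps.
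\begin{enumerate}
\item Fine fluctuations of $\gamma$ near a time $s$ are Gaussian vectors in $T_{\gamma_s}M$, and they are parallel transported when $\gamma_s$ is moved. From products of $N$ such vectors we build a complex functional $y$ of unit size with $|D^jy|\lesssim N^{j/2}$ for $j\le2$. After $\gamma_s$ has been displaced by $\tau$ in one direction, a displacement of order $(N\tau)^{-1}$ in a second direction reverses the sign of $y$.
\item Suitable vector fields acting on disjoint intervals of $s$ commute. This produces exactly divergence-free fields which move $\gamma_s$ in a prescribed way with high probability, and which fix the path outside a short interval.
\item Using infinitely many such intervals, we let the sign of $\re y_{k+1}$ decide whether $y_k$ is reversed. Up to factors exponential in $k$, the field that does this has $\sigma$ derivatives of size $N_{k+1}^{\sigma/2}/(N_k\tau_k)$. These quantities can be made summable for all $\sigma<2$ at once.
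\end{enumerate}
The passage of a sign from each level to the next follows the pattern of \cite{De}. The use of the scale $N^{-1/2}$ for sections of an $N$-th tensor power is familiar from Donaldson's work \cite{Do}.

\subsection{Statement of the main results}
We write $bF:=\brk{b,DF}_H$, and $\E$ for integration against $\mu$.

\begin{definition}[Bounded weak solution]\label{def:weak}
Let $b\in C([t_0,t_1];L^2(W;H))$. We call $b$ \emph{divergence-free} if $\E[b_tF]=0$ for all $t$ and all cylindrical $F$. A \emph{bounded weak solution} of \eqref{eq:CE} is a weak-$*$ continuous map $\rho:[t_0,t_1]\to L^\infty(W)$ such that, for all $t$ and all cylindrical $F$,
\begin{equation}\label{eq:weak}
\E[\rho_tF]-\E[\rho_{t_0}F]=\int_{t_0}^t\E[\rho_r\,b_rF]\,\ud r.
\end{equation}
\end{definition}

For a separable Hilbert space $\cK$ and $1<p<\infty$, the Sobolev space $\D^{1,p}(\cK)$ is the domain of the closure of $D$ in $L^p(W;\cK)$, starting from finite sums of cylindrical functions times vectors of $\cK$. Our result can be stated using these spaces alone.

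\begin{theorem}[Uniqueness characterizes flatness]\label{thm:simple}
The following are equivalent.
\begin{enumerate}
\item $M$ is flat.
\item For every time-independent, divergence-free $b\in\bigcap_{p<\infty}\D^{1,p}(H)$, bounded weak solutions of \eqref{eq:CE} on $[0,1]$ are determined by their initial data.
\end{enumerate}
\end{theorem}

Our examples have almost two derivatives. We measure this by real interpolation, for which see \cite{BL}.

\begin{definition}\label{def:spaces}
Put $\D^{0,p}(\cK):=L^p(W;\cK)$ and $\D^{2,p}(\cK):=\{F\in\D^{1,p}(\cK):DF\in\D^{1,p}(H\otimes\cK)\}$, with the Hilbert-Schmidt norm on tensor products. For $0<\sigma<2$ let $\mathbb B^{\sigma,p}:=(\D^{0,p}(H),\D^{2,p}(H))_{\sigma/2,1}$. Finally, let
\[
\D^{2-}(H):=\bigcap_{1<p<\infty}\ \bigcap_{0<\sigma<2}\D^{1,p}(H)\cap\mathbb B^{\sigma,p},
\]
with the topology given by all these norms.
\end{definition}

The only property of $\mathbb B^{\sigma,p}$ that we need, besides completeness, is
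\begin{equation}\label{eq:interp}
\nrm{Z}_{\mathbb B^{\sigma,p}}\le C\nrm{Z}_{\D^{0,p}}^{1-\sigma/2}\nrm{Z}_{\D^{2,p}}^{\sigma/2}.
\end{equation}
Any other real or complex interpolation space would therefore serve equally well.

\begin{theorem}[Non-uniqueness below two derivatives]\label{thm:main}
Suppose that $M$ is not flat.
\begin{enumerate}
\item There is a divergence-free $b\in C^\infty([0,1];\D^{2-}(H))$ for which \eqref{eq:CE} has a bounded weak solution with $\rho_0=0$ and $\rho_1\ne0$.
\item There is a time-independent, divergence-free $\bar b\in\D^{2-}(H)$, whose values are paths vanishing near $s=1$, for which \eqref{eq:CE} has a nonzero bounded weak solution on $[0,1]$ with $\rho_0=0$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:flat}
Theorem \ref{thm:main} gives (2)$\Rightarrow$(1) in Theorem \ref{thm:simple}. If $M$ is flat, then by Proposition \ref{prop:calculus} below $D$ is the Malliavin derivative of the anti-development of $\gamma$, and our Sobolev spaces and weak solutions are those of the classical Wiener space. The implication (1)$\Rightarrow$(2) is then contained in \cite[Theorem 3.1]{AF}, which gives uniqueness of bounded solutions whenever $b\in L^1_t\D^{1,p}(H)$ is divergence-free and $p>1$.
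\end{remark}

\begin{remark}
Normalize the solution in Theorem \ref{thm:main}(2) so that $|\rho|\le1$. Then $\mu$ and $(1+\rho_t)\mu$ are different curves of probability measures which solve the continuity equation and start from $\mu$. So uniqueness also fails among nonnegative solutions. Moreover, $\bar b$ is skew-symmetric in $L^2(W)$ on cylindrical functions but is not essentially skew-adjoint, since that property would imply uniqueness.
\end{remark}

\begin{remark}
We make no claim about fields with two or more derivatives, nor about fields whose derivative is exponentially integrable as in \cite{Cr,BM}.
\end{remark}

\subsection{Outline of the paper}
Section \ref{sec:abstract} reduces non-uniqueness to finding a sequence of fields which approximately transport a weakly null sequence of functions. The fields are built in Section \ref{sec:fields} and the functions in Section \ref{sec:chaos}. In Section \ref{sec:cascade} we estimate the transport errors and obtain Theorem \ref{thm:main}(1). Section \ref{sec:auto} removes the dependence on time. Appendix \ref{app:calculus} contains the proof of Proposition \ref{prop:calculus}, and Appendix \ref{app:loops} transfers the example to pinned paths and loops.

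\subsection{Notations and conventions}\label{subsec:notation}
\begin{itemize}
\item The variable $s$ runs along a path, while $t$ and $r$ are evolution times. A vector field \emph{vanishes on} $J\subset[0,1]$ if its values do, as functions of $s$. We put $\cF_s:=\sigma(\gamma_{s'}:s'\le s)$, and $\nrm{\cdot}_p$ is the norm of $L^p(W)$.
\item We embed $M$ isometrically in a Euclidean space, with second fundamental form $\mathrm{II}$, and regard $U_s$ as a matrix. The standard basis of $\R^n$ is $e_1,\dots,e_n$.
\item The anti-development $B_s=\int_0^sU^T\ud\gamma$ is a Brownian motion in $\R^n$ generating $(\cF_s)$. We write $\partial F=(\partial_sF)_s$ for the Malliavin derivative with respect to $B$, and $\nrm{\cdot}_{m,p}$ for the corresponding flat Sobolev norms. The Fr\'echet space on which all these norms are finite is $\cS(\cK)$, or $\cS$ for scalar functions.
\item We put $\Ric_s:=U_s^T\Ric\,U_s$ and $\Omega_s(u,v):=U_s^T\Riem(U_su,U_sv)U_s\in\mathfrak{so}(n)$. For $h\in H$,
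\[
q_h(s):=\int_0^s\Omega_{s'}(\circ\,\ud B_{s'},h_{s'}),\qquad \delta h:=\int_0^1\brk{\dot h_s+\tfrac12\Ric_sh_s,\ud B_s}.
\]
For a finite sum $X=\sum F_ch_c$ with $F_c\in\cS$ and $h_c\in H$, we put $\delta X:=\sum(F_c\,\delta h_c-D_{h_c}F_c)$.
\end{itemize}

All our computations on $W$ rest on the following form of the intertwining formula of Bismut, Driver and Cruzeiro-Malliavin.

\begin{proposition}\label{prop:calculus}
Cylindrical functions are dense in $\cS$. We have $\cS(\cK)\subset\D^{2,p}(\cK)$ and $\nrm{DF}_{m,p}\le C_{m,p}\nrm{F}_{m+2,2p}$. On $\cS$ the operator $D$ obeys the chain rule, and
\begin{equation}\label{eq:intertwine}
D_hF=\int_0^1\brk{\partial_sF,\dot h_s+\tfrac12\Ric_sh_s}\,\ud s+\int_0^1\brk{q_h(s)\partial_sF,\ud B_s},
\end{equation}
the last term being a Skorokhod integral. Moreover,
\begin{equation}\label{eq:bismut}
D_h\gamma_s=U_sh_s,\qquad D_hU_s=U_sq_h(s)+\mathrm{II}(U_sh_s,U_s\,\cdot\,),
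\end{equation}
and $\E[XF]=\E[F\,\delta X]$ for $F\in\cS$ and $X$ as above. Finally, the map $q(s):h\mapsto q_h(s)$ belongs to $\cS(H\otimes\mathfrak{so}(n))$ and satisfies
\begin{equation}\label{eq:q}
\nrm{q(s)-q(s')}_{m,p}\le C_{m,p}|s-s'|^{1/2}.
\end{equation}
\end{proposition}

In particular, every $F\in\cS$ may be used as a test function in Definition \ref{def:weak}.

\section{Abstract criterion for non-uniqueness}\label{sec:abstract}
We shall not construct the flow of any vector field. Weak solutions can be obtained by duality, and they can be tracked by pairing them with smooth approximate solutions. The following definition records what this requires.

\begin{definition}\label{def:carry}
Let $Z\in\cS(H)$ and $v,v'\in L^\infty(W)$. We say that $Z$ \emph{carries $v$ to $v'$ with error $\mathfrak e$} if there is $F\in C^1([0,1];\cS)$ with
\[
\nrm{F(0)-v}_1+\nrm{F(1)-v'}_1+\int_0^1\nrm{\partial_rF+ZF}_1\,\ud r\le\mathfrak e.
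\]
\end{definition}

Fix a nonnegative $\beta\in C_c^\infty((\frac12,1))$ with integral $1$, and put $\beta_j(t):=2^j\beta(2^jt)$.

\begin{theorem}\label{thm:abstract}
For $j\ge1$, let $\mathsf Z_j\in\cS(H)$ be divergence-free and let $\mathsf v_j$ be real with $|\mathsf v_j|\le1$. Assume the following.
\begin{enumerate}
\item (Small fields) $\nrm{\mathsf Z_j}_2\to0$ faster than any exponential in $j$.
\item (Approximate transport) $\mathsf Z_j$ carries $\mathsf v_j$ to $\mathsf v_{j+1}$ with error $\mathfrak e_j$, where $\sum_j\mathfrak e_j<\inf_j\E[\mathsf v_j^2]$.
\item (Mixing) A subsequence of $(\mathsf v_j)$ converges weakly to $0$ in $L^2(W)$.
\end{enumerate}
Then for the divergence-free field
\begin{equation}\label{eq:b}
b_t:=-\sum_{j\ge1}\beta_j(t)\,\mathsf Z_j,
\end{equation}
equation \eqref{eq:CE} has a weak solution on $[0,1]$ with $|\rho|\le1$, $\rho_0=0$ and $\E[\rho_1\mathsf v_1]>0$.
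\end{theorem}

We first record that bounded solutions always exist.

\begin{lemma}\label{lem:exist}
Let $b\in C([t_0,1];L^2(W;H))$ be divergence-free and $v\in L^\infty(W)$. Then \eqref{eq:CE} has a weak solution with $\rho_{t_0}=v$ and $\nrm{\rho_t}_\infty\le\nrm{v}_\infty$ for all $t$.
\end{lemma}

\begin{proof}
Let $F\in C^1([t_0,1];\cS)$ with $F(1)=0$, and put $G:=\partial_tF+bF$. For $a>0$, the chain rule and the divergence-free condition give
\[
\Big|\frac{\ud}{\ud t}\E\sqrt{a^2+F^2}\Big|=\Big|\E\frac{FG}{\sqrt{a^2+F^2}}\Big|\le\nrm{G(t)}_1.
\]
Letting $a\to0$, we get $\nrm{F(t_0)}_1\le\nrm{G}_{L^1((t_0,1)\times W)}$. So $G\mapsto-\E[vF(t_0)]$ is a well-defined functional of norm at most $\nrm v_\infty$ on a subspace of $L^1((t_0,1)\times W)$. By the Hahn-Banach theorem it is represented by a function $\rho$ with $|\rho|\le\nrm v_\infty$. Taking for $F$ a function of $t$ times a cylindrical function, we obtain \eqref{eq:weak} for almost every $t$. The right side of \eqref{eq:weak} is continuous in $t$, so a modification on a null set of times makes $\rho$ weak-$*$ continuous.
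\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abstract}]
By (1), $b\in C([0,1];L^2(W;H))$. Let $t_j:=2^{-j}$, and let $\rho$ be a weak solution on $[t_{j+1},t_j]$ with $|\rho|\le1$. Take $F$ as in Definition \ref{def:carry} and put $r(t):=\int_t^{t_j}\beta_j$. Then
\[
\frac{\ud}{\ud t}\E[\rho_tF(r(t))]=-\beta_j(t)\,\E\big[\rho_t\,(\partial_rF+\mathsf Z_jF)(r(t))\big],
\]
and therefore
\begin{equation}\label{eq:pairing}
\big|\E[\rho_{t_j}\mathsf v_j]-\E[\rho_{t_{j+1}}\mathsf v_{j+1}]\big|\le\mathfrak e_j.
\end{equation}

Let $\rho^j$ be a solution on $[t_j,1]$ with datum $\mathsf v_j$ given by Lemma \ref{lem:exist}, and set $\rho^j_t:=\mathsf v_j$ for $t\le t_j$. Since $b=0$ on $[t_1,1]$, summing \eqref{eq:pairing} gives
\[
\E[\rho_1^j\mathsf v_1]\ge\inf_i\E[\mathsf v_i^2]-\sum_i\mathfrak e_i>0.
\]
For each cylindrical $F$, the functions $t\mapsto\E[\rho^j_tF]$ are Lipschitz uniformly in $j$. Hence we can refine the subsequence in (3) so that $\rho^j_t$ converges weak-$*$ for every $t$. The limit $\rho$ satisfies $\rho_0=0$ by (3), satisfies \eqref{eq:weak} by dominated convergence, and inherits the lower bound above.
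\end{proof}

\section{Construction of divergence-free fields via locality}\label{sec:fields}
By a \emph{local field} we mean an element of $\cS(H)$ of the form
\begin{equation}\label{eq:local}
X_s=\zeta(s)\,U_a^TV(\gamma_a),
\end{equation}
where $\zeta\in C_c^\infty((0,1))$, $a\in[0,1]$, and $V$ is a smooth vector field on $M$. It is \emph{based on} a closed interval $J$ if $J$ contains $a$ and the support of $\zeta$. By \eqref{eq:bismut}, it moves the point $\gamma_s$ with velocity $X\gamma_s=\zeta(s)U_sU_a^TV(\gamma_a)$. Two such fields admit a stream function construction.

\begin{lemma}\label{lem:stream}
Let $X,Y$ be local fields based on disjoint intervals, and let $\psi\in\cS$. Then the field $\delta(\psi Y)\,X-\delta(\psi X)\,Y$ is divergence-free.
\end{lemma}

\begin{proof}
Let $X$ be based on $J$. If $h$ vanishes on $J$, then $q_h$ is constant on $J$. For $s,a\in J$, \eqref{eq:bismut} then gives $D_h\gamma_a=0$ and
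\[
D_h(U_sU_a^T)=U_s\big(q_h(s)-q_h(a)\big)U_a^T=0.
\]
Since $Y$ vanishes on $J$, it follows that $Y(X\gamma_s)=0$ for every $s$. In the same way $X(Y\gamma_s)=0$. Now let $F=f(\gamma_{s_1},\dots,\gamma_{s_l})$, with $f$ extended smoothly to the ambient space. Both $Y(XF)$ and $X(YF)$ equal $\sum_{i,j}\partial_i\partial_jf(X\gamma_{s_i},Y\gamma_{s_j})$. Integrating by parts,
\[
\E[\delta(\psi Y)XF-\delta(\psi X)YF]=\E\big[\psi\,\big(Y(XF)-X(YF)\big)\big]=0.\qedhere
\]
\end{proof}

For $k\ge2$ let
\[
I_k:=\big(\tfrac12-2^{-k},\tfrac12-2^{-k-1}\big),\qquad R_k:=1+\sqrt{2k},
\]
and let $s_k$ be the midpoint of $I_k$. Choose a smooth $\zeta_k$, supported in the middle half of $I_k$ and equal to $1$ on the middle quarter, with $\int\dot\zeta_k^2\le C2^k$. For a smooth vector field $V$ on $M$ put $X_V:=\zeta_kU_{s_k}^TV(\gamma_{s_k})$.

We use a parameter $0<\eps<|I_k|/8$, to be chosen at the end. Let $w_0$ be smooth and supported in an interval of length $\eps$ inside the open first quarter of $I_k$, with $\int\dot w_0^2=1$. Put
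\[
Y:=w_0e_1,\qquad\eta:=\int_0^1\dot w_0\,\ud B^1.
\]
The variable $\eta$ is a standard Gaussian, and it is bounded in $\cS$ uniformly in $k$ and $\eps$. Fix also a smooth $\vartheta:\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

\begin{proposition}\label{prop:fields}
For each $k$, $\eps$ and $V$ there is a divergence-free field $Z_V=\Gamma X_V+\Gamma'Y$, with $\cF_{1/2}$-measurable coefficients $\Gamma,\Gamma'\in\cS$, which has the following properties.
\begin{enumerate}
\item $\nrm{Z_V}_{\D^{2,p}}\le C_pe^{5k}\nrm V_{C^6}$, with $C_p$ independent of $k$, $\eps$ and $V$.
\item For fixed $k$ and $p$, $\nrm{(\Gamma-1)1_{\{\eta\le R_k\}}}_p\to0$ as $\eps\to0$.
\end{enumerate}
\end{proposition}

Note that $Z_V$ vanishes outside $I_k$.

\begin{proof}
The function $\Phi(z):=\int_0^\infty e^{zu-u^2/2}\,\ud u$ satisfies $\Phi'-z\Phi=1$ and $|\Phi^{(j)}(z)|\le C_je^{\max(z,0)^2}$. Put $\psi(z):=-\vartheta(z-R_k)\Phi(z)$. Since $(R_k+1)^2\le8+4k$, we have
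\begin{equation}\label{eq:psi}
|\psi^{(j)}|\le C_je^{4k},\qquad z\psi(z)-\psi'(z)=1\quad\text{for }z\le R_k.
\end{equation}
The field $Y$ is of the form \eqref{eq:local} with $a=0$. It is based on an interval lying to the left of the middle half of $I_k$, on which $X_V$ is based. By Lemma \ref{lem:stream}, we obtain a divergence-free field by taking
\[
\Gamma:=\delta(\psi(\eta)Y)=\psi(\eta)\,\delta Y-\psi'(\eta)\,Y\eta,\qquad\Gamma':=-\delta(\psi(\eta)X_V)=-\psi(\eta)\,\delta X_V.
\]
Here we used $X_V\eta=0$, which follows from \eqref{eq:intertwine}. Proposition \ref{prop:calculus} bounds $X_V$ and $\delta X_V$ in $\D^{2,p}$ by $C_p2^{k/2}\nrm V_{C^6}$, and bounds $\eta$, $\delta Y$ and $Y\eta$ by $C_p$. Together with \eqref{eq:psi} and H\"older's inequality, this proves (1).

Since $|w_0|\le\sqrt\eps$ and $w_0$ is supported in an interval of length $\eps$, we have $\sup_s\nrm{q_Y(s)}_p\le C_p\eps$. The definition of $\delta$ and \eqref{eq:intertwine} then give $\delta Y-\eta\to0$ and $Y\eta\to1$ in every $L^p$. Now (2) follows from \eqref{eq:psi}.
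\end{proof}

\section{Construction of the functionals $y$ via high Wiener chaos}\label{sec:chaos}
From now on $M$ is not flat. Choose a point and an orthonormal frame $E=(E_1,\dots,E_n)$ at that point such that $\brk{\Riem(E_1,E_2)E_2,E_1}\ne0$. Take coordinates $x$ centered there, with $\partial_a=E_a$ at the origin. Extend $E$ to a smooth orthonormal frame on $\{x^1=0\}$, and then by parallel transport along the $x^1$-lines. Define $\omega_a(x)\in\mathfrak{so}(n)$ and $\alpha=(\alpha_1,\dots,\alpha_n)$ by
\[
\nabla_{\partial_a}E=E\omega_a,\qquad\alpha_a:=(\omega_a)_{12}.
\]
Then $\omega_1=0$, and hence $\partial_1\alpha_2=\brk{\Riem(\partial_1,\partial_2)E_2,E_1}$.

Write $Q_j:=\{|x|<j\}$. After dilating the coordinates, we may assume that the chart contains $\overline{Q_5}$ and that $\partial_1\alpha_2$ has no zero there. Consequently, for $0<\tau<1$, the function
\begin{equation}\label{eq:kappa}
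\kappa_\tau(x):=\alpha_2(x)-\alpha_2(x-\tau e_1)\quad\text{satisfies}\quad\nrm{1/\kappa_\tau}_{C^6(Q_3)}\le C/\tau.
\end{equation}
This is the only place where the curvature assumption is used. For $1\le j\le4$, fix $\chi_j\in C_c^\infty(Q_{j+1};[0,1])$ equal to $1$ on $Q_j$.

We first work in finite dimensions. Let $\xi=(\xi_1,\dots,\xi_\ell)\in(\R^n)^\ell$. Let $\cP$ be the class of smooth functions $f(x,\xi)$ which vanish for $x$ outside a compact subset of $Q_4$, and whose derivatives of all orders grow at most polynomially in $\xi$. Put
\[
L_a:=\partial_a-\sum_i(\omega_a(x)\xi_i)\cdot\partial_{\xi_i},\qquad L_V:=\sum_aV^aL_a.
\]
Thus $L_a$ moves $x$ along $\partial_a$ while keeping the tangent vectors $E(x)\xi_i$ parallel. We write $\nrm{\cdot}_{L^p_\xi}$ for the $L^p$ norm under the standard Gaussian measure in $\xi$. Derivatives in $\xi$ are measured in the Hilbert-Schmidt norm.

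\begin{lemma}\label{lem:model}
For every integer $N\ge16$ there are $\ell$ and a complex-valued $y\in\cP$ with the following properties, where the constants do not depend on $N$.
\begin{enumerate}
\item If $\mathcal D$ is a product of $j\le2$ operators taken from $L_1,\dots,L_n,\partial_\xi$, then $\sup_x\nrm{\mathcal Dy}_{L^p_\xi}\le C_pN^{j/2}$.
\item For $0\le\tau<1$ let $y^\tau(x,\xi):=y(x-\tau e_1,\xi)$. Then $\nrm{L_2y^\tau-\ii N\kappa_\tau y^\tau}_{L^2_\xi}\le C\sqrt N$ for $x\in Q_3$ and $\tau>0$.
\item For every $x$, the law of $y(x,\cdot)$ is symmetric about $0$. For $x\in Q_2$ and $d>0$, the event $|\re y(x,\cdot)|<d$ has probability at most $C(d+N^{-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: Polynomials.} Fix a real $\lambda\in C_c^\infty(\R^n)$ with $\sum_{\nu\in\mathbb Z^n}\lambda(z-\nu)^2=1$. Below, $\nu$ ranges over the finitely many points of $\mathbb Z^n$ for which $\lambda(\sqrt N\alpha-\nu)$ does not vanish identically on $Q_3$. Let $K:=2^{N^2}$, and label the vectors $\xi_i$ as $\xi_{l,\nu,j}$ with $1\le l\le K$ and $1\le j\le N$. For a family $\mathsf T=(\mathsf T_\nu)$ in $(\mathbb C^n)^{\otimes N}$, put $|\mathsf T|^2:=\sum_\nu|\mathsf T_\nu|^2$ and
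\[
P[\mathsf T]:=K^{-1/2}\sum_{l=1}^KP_l,\qquad P_l:=\sum_\nu\mathsf T_\nu\cdot(\xi_{l,\nu,1}\otimes\dots\otimes\xi_{l,\nu,N}),
\]
where the dot denotes the bilinear pairing.

For $j\le2$, the tensors $\partial_\xi^jP_l$ are independent and centered, and $\nrm{\partial_\xi^jP_l}_{L^2_\xi}\le N^{j/2}|\mathsf T|$, with equality for $j=0$. By hypercontractivity, passing from $L^2_\xi$ to $L^p_\xi$ costs at most a factor $(p-1)^{N/2}$. Rosenthal's inequality for independent centered Hilbert-valued variables \cite{Pi} states that
\[
\Big\Vert\sum_l G_l\Big\Vert_{L^p}\le C_p\Big(\sum_l\nrm{G_l}_{L^2}^2\Big)^{1/2}+C_p\Big(\sum_l\nrm{G_l}_{L^p}^p\Big)^{1/p},\qquad p\ge2.
\]
For $p\ge4$, the quantity $K^{1/p-1/2}(p-1)^{N/2}$ is bounded in $N$. Hence, for all $p<\infty$,
\begin{equation}\label{eq:moments}
\nrm{\partial_\xi^jP[\mathsf T]}_{L^p_\xi}\le C_pN^{j/2}|\mathsf T|,\qquad j=0,1,2.
\end{equation}

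\emph{Step 2: The section.} For a matrix $A$, let $A^{[N]}$ be the sum of its actions on the $N$ factors of $(\mathbb C^n)^{\otimes N}$. If $\mathsf T$ depends on $x$, the antisymmetry of $\omega_a$ gives
\begin{equation}\label{eq:cov}
L_aP[\mathsf T]=P[\nabla_a\mathsf T],\qquad\nabla_a:=\partial_a+\omega_a^{[N]}.
\end{equation}
Let $\be:=(e_1+\ii e_2)/\sqrt2$. For $A\in\mathfrak{so}(n)$ put $\hat A:=A-\ii A_{12}\,\mathrm{Id}$. Then $\hat A\be$ lies in the span of $e_3,\dots,e_n$, so it is orthogonal to $\be$. For $A,A'\in\mathfrak{so}(n)$ it follows that
\begin{equation}\label{eq:hat}
A^{[N]}=\ii NA_{12}+\hat A^{[N]},\quad|\hat A^{[N]}\be^{\otimes N}|\le C\sqrt N|A|,\quad|\hat A'^{[N]}\hat A^{[N]}\be^{\otimes N}|\le CN|A||A'|.
\end{equation}
Indeed, $\hat A^{[N]}\be^{\otimes N}$ is a sum of $N$ orthogonal terms. In the last expression there are $N$ terms in which both matrices act on the same factor. The remaining terms, grouped by the unordered pair of factors involved, are orthogonal.

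Now define
\[
y:=P[\Psi(x)],\qquad\Psi_\nu:=g_\nu\,\be^{\otimes N},\qquad g_\nu(x):=\chi_2(x)\,\lambda\big(\sqrt N\alpha(x)-\nu\big)\,e^{-\ii\sqrt N\nu\cdot x}.
\]
Then $|\Psi|=\chi_2$. Consider a function of the form $G(x,\sqrt N\alpha(x)-\nu)e^{-\ii\sqrt N\nu\cdot x}$. The operator $N^{-1/2}(\partial_a+\ii N\alpha_a)$ acts on it by replacing $G(x,z)$ with
\[
N^{-1/2}\partial_{x^a}G+\partial_a\alpha\cdot\partial_zG+\ii z_aG.
\]
If $G$ is smooth and compactly supported, this new function has bounded derivatives uniformly in $N$, and its support is no larger. Thus applying $j\le2$ of the operators $\partial_a+\ii N\alpha_a$ to $g_\nu$ gives a function of size $O(N^{j/2})$. At each $x$, only a bounded number of indices $\nu$ contribute. Since $\nabla_a=(\partial_a+\ii N\alpha_a)+\hat\omega_a^{[N]}$, we deduce from \eqref{eq:hat} that
\begin{equation}\label{eq:section}
|\nabla_a\Psi|\le C\sqrt N,\qquad|\nabla_{a'}\nabla_a\Psi|\le CN.
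\end{equation}

\emph{Step 3: Conclusion.} Property (1) follows from \eqref{eq:moments}, \eqref{eq:cov} and \eqref{eq:section}, together with the pointwise bound $|[L_a,\partial_\xi]y|\le C|\partial_\xi y|$.

For (2), put $x':=x-\tau e_1$ and $A:=\omega_2(x)-\omega_2(x')$, so that $A_{12}=\kappa_\tau(x)$. By \eqref{eq:cov} and \eqref{eq:hat},
\[
L_2y^\tau=P\big[(\nabla_2\Psi)(x')+A^{[N]}\Psi(x')\big]=\ii N\kappa_\tau y^\tau+P\big[(\nabla_2\Psi)(x')+\hat A^{[N]}\Psi(x')\big].
\]
The last term is $O(\sqrt N)$ in $L^2_\xi$.

For (3), changing the sign of all the vectors $\xi_{l,\nu,1}$ changes the sign of $y$. If $x\in Q_2$, then $|P_l|^2$ has mean $1$, while $P_l^2$ has mean $0$ because $\be\cdot\be=0$. So $\re P_l$ has variance $\frac12$, and its third absolute moment is at most $2^{3N/2}$. By the Berry-Esseen theorem, the probability in question is at most $Cd+C2^{3N/2}K^{-1/2}\le C(d+N^{-1})$.
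\end{proof}

We now realize the variables $(x,\xi)$ on path space. Given $k$, $\ell$ and $\eps$, choose functions $w_1,\dots,w_\ell\in C_c^\infty((s_k,s_k+\eps))$ whose derivatives are orthonormal in $L^2$. Put
\[
O:=(\chi_4E^T)(\gamma_{s_k})\,U_{s_k},\qquad\xi_i:=O\int_0^1\dot w_i\,\ud B,\qquad[f]:=f(\gamma_{s_k},\xi)\quad\text{for }f\in\cP.
\]
Then $[f]\in\cS$. On the event $\gamma_{s_k}\in Q_4$ the matrix $O$ is orthogonal. On this event, therefore, \emph{the conditional law of $\xi$ given $\cF_{s_k}$ is exactly the standard Gaussian law}. The next lemma says that, as $\eps\to0$, moving $\gamma_{s_k}$ acts on $[f]$ through the operators $L_a$.

\begin{lemma}\label{lem:transplant}
Fix $k$, $\ell$ and $f\in\cP$.
\begin{enumerate}
\item Every vector field which vanishes on $I_k$ annihilates $[f]$.
\item For $j\le2$ and $p\ge2$,
\[
\limsup_{\eps\to0}\nrm{[f]}_{\D^{j,p}}\le C_p\max_{\mathcal D}\sup_x\nrm{\mathcal Df}_{L^{2p}_\xi},
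\]
where $\mathcal D$ ranges over products of at most $j$ of the operators $L_1,\dots,L_n,\partial_\xi$. The constant $C_p$ does not depend on $k$, $\ell$ or $f$.
\item For every $V$, we have $\nrm{(Z_V[f]-[L_Vf])1_{\{\eta\le R_k\}}}_1\to0$ as $\eps\to0$. The convergence is uniform over functions $f$ whose first derivatives obey a common polynomial bound.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to compute on the event $\gamma_{s_k}\in Q_4$, since $f$ and all its derivatives vanish elsewhere. Let $\mathbf d^a:=D\big((\chi_4x^a)(\gamma_{s_k})\big)$. By \eqref{eq:bismut} and \eqref{eq:intertwine},
\begin{align*}
D_hO&=-\sum_a\brk{\mathbf d^a,h}_H\,\omega_aO+Oq_h(s_k),\\
D_h\int\dot w_i\,\ud B&=\int\dot w_i\big(\dot h+\tfrac12\Ric_sh\big)\,\ud s-\int\dot w_i\,q_h(s)\,\ud B_s.
\end{align*}
Therefore
\[
D_h\xi_i=-\sum_a\brk{\mathbf d^a,h}_H\,\omega_a\xi_i+O\int\dot w_i\dot h\,\ud s+O\,\mathfrak r_i(h),
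\]
where
\[
\mathfrak r_i(h):=\frac12\int\dot w_i\,\Ric_sh_s\,\ud s-\int\dot w_i\big(q_h(s)-q_h(s_k)\big)\,\ud B_s.
\]
By the chain rule,
\begin{equation}\label{eq:Df}
D[f]=\sum_a[L_af]\,\mathbf d^a+\sum_iw_i\,O^T[\partial_{\xi_i}f]+\cR_f,\qquad\brk{\cR_f,h}_H:=\sum_i[\partial_{\xi_i}f]\cdot O\,\mathfrak r_i(h).
\end{equation}
If $h$ vanishes on $[s_k,s_k+\eps]$, then $q_h$ is constant there, and $h$ is orthogonal to all three terms in \eqref{eq:Df}. This proves (1). It also shows that $Y[f]=0$.

By \eqref{eq:q} and the bound $\int|\dot w_i|\le\sqrt\eps$, we have $\nrm{\mathfrak r_i}_{m,p}\le C_{m,p}\sqrt\eps$. The $\xi_i$ remain bounded in $\cS$ as $\eps\to0$, and $\ell$ is fixed. Hence $\cR_f\to0$ in $\cS(H)$, and so $\cR_f$ and $D\cR_f$ tend to $0$ in every $L^p$.

The paths $w_ie_c$ are orthonormal in $H$, so the second term in \eqref{eq:Df} has norm $|[\partial_\xi f]|$. Now differentiate \eqref{eq:Df}, and apply \eqref{eq:Df} again to the coefficients $L_af$ and $\partial_{\xi_i}f$. Using orthonormality once more, we find for $j\le2$ that
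\[
|D^j[f]|\le C\Big(1+|DO|+\sum_a|D\mathbf d^a|\Big)\sum_{\mathcal D}|[\mathcal Df]|+o(1),
\]
where $C$ does not depend on $\ell$, and $o(1)$ tends to $0$ in every $L^p$. The $L^{2p}$ norms of $DO$ and $D\mathbf d^a$ are bounded uniformly in $k$. H\"older's inequality and the conditional law of $\xi$ now give (2).

Finally, $X_V$ is constant in $s$ on $[s_k,s_k+\eps]$ and moves $\gamma_{s_k}$ with velocity $V$. Thus \eqref{eq:Df} gives
\[
Z_V[f]=\Gamma X_V[f]=\Gamma\big([L_Vf]+\brk{\cR_f,X_V}_H\big),
\]
and (3) follows from Proposition \ref{prop:fields}(2).
\end{proof}

\section{Proof of Theorem \ref{thm:main}(1)}\label{sec:cascade}
For $k\ge2$ set
\[
N_k:=2^{k^2},\qquad\tau_k:=2^{-k^{3/2}},\qquad V_k:=\tau_k\chi_2\,\partial_1,\qquad V_k':=\frac{\chi_2}{N_k\kappa_{\tau_k}}\,\partial_2.
\]
By \eqref{eq:kappa}, $\nrm{V_k'}_{C^6}\le C/(N_k\tau_k)$. On the interval $I_k$ we use the function $y$ of Lemma \ref{lem:model} with $N=N_k$, and we write
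\[
y_k:=[y],\qquad\tilde y_k:=[y^{\tau_k}],\qquad\eta_k:=\eta.
\]
By Lemmas \ref{lem:model} and \ref{lem:transplant}, we can fix $\eps=\eps_k$ so small that
\begin{align}
\nrm{y_k}_{\D^{j,p}}&\le C_pN_k^{j/2}&&\text{for }j\le2\text{ and integers }2\le p\le k,\label{eq:choice1}\\
\big\Vert\big(Z_V[y^{r\tau_k}]-[L_Vy^{r\tau_k}]\big)1_{\{\eta_k\le R_k\}}\big\Vert_1&\le4^{-k}&&\text{for }V\in\{V_k,V_k'\}\text{ and }0\le r\le1.\label{eq:choice2}
\end{align}
Each $y_k$ belongs to $\cS$, so after enlarging $C_p$ the bound \eqref{eq:choice1} holds for all $k$ and $p$.

Let $\Sigma:\R\to[-1,1]$ be smooth, odd, and equal to $1$ on $[1,\infty)$. For $z\in\mathbb C$ put $\Sigma_k(z):=\Sigma(2^k\re z)$. Our vector fields are
\[
Z_k:=Z_{V_k},\qquad Z_k':=\varphi_{k+1}Z_{V_k'},\qquad\text{where}\quad\varphi_{k+1}:=\frac\pi2\big(1-\Sigma_{k+1}(y_{k+1})\big).
\]
Both vanish outside $I_k$. By Lemma \ref{lem:transplant}(1) we have $Z_{V_k'}\varphi_{k+1}=0$, so $Z_k'$ is divergence-free as well.

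\begin{lemma}\label{lem:cost}
In each of the norms defining $\D^{2-}(H)$, the fields $Z_k$ and $Z_k'$ tend to $0$ faster than any exponential in $k$.
\end{lemma}

\begin{proof}
Proposition \ref{prop:fields} gives $\nrm{Z_k}_{\D^{2,p}}\le C_pe^{5k}\tau_k$, which settles the case of $Z_k$. By \eqref{eq:choice1} and the chain rule, $\nrm{\varphi_{k+1}}_{\D^{j,p}}\le C_p4^kN_{k+1}^{j/2}$ for $j\le2$. Hence
\[
\nrm{Z_k'}_{\D^{j,p}}\le C_pe^{7k}\frac{N_{k+1}^{j/2}}{N_k\tau_k}=C_pe^{7k}\,2^{\frac j2(k+1)^2-k^2+k^{3/2}},\qquad j=0,1,2.
\]
By \eqref{eq:interp}, the same bound holds in $\mathbb B^{\sigma,p}$ with $\sigma$ in place of $j$. For $j=1$ and for $\sigma<2$, the coefficient of $k^2$ in the exponent is negative.
\end{proof}

Next we define the functions to be transported. Fix a nonzero $\chi_0\in C_c^\infty(Q_{1/2};[0,1])$ and an integer $k_0\ge2$. For $k\ge k_0$ put
\[
A_k:=\chi_0(\gamma_{1/2})\prod_{k_0\le j<k}\Sigma_j(\tilde y_j),\qquad v_k:=A_k\Sigma_k(y_k),\qquad v_k':=A_k\Sigma_k(\tilde y_k).
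\]
Thus $v_{k+1}=v_k'\,\Sigma_{k+1}(y_{k+1})$. Let $\mathcal B_k$ be the event that $\chi_0(\gamma_{1/2})\ne0$ and at least one of the following occurs:
\[
\gamma_{s_k}\notin Q_1,\qquad\eta_k>R_k-1,\qquad|\re y_k|<2^{-k},\qquad|\re\tilde y_k|<2^{-k}.
\]
For the first we use $\E|\gamma_{1/2}-\gamma_{s_k}|^2\le C2^{-k}$, and for the second the Gaussian tail bound. If $\gamma_{s_k}\in Q_1$, then Lemma \ref{lem:model}(3) applies to the last two. We conclude that
\begin{equation}\label{eq:bad}
\mu(\mathcal B_k)\le C2^{-k}.
\end{equation}

\begin{proposition}[Transport estimate]\label{prop:transport}
The field $Z_k$ carries $v_k$ to $v_k'$, and the field $Z_k'$ carries $v_k'$ to $v_{k+1}$. In both cases the error is at most $C2^{-k}$, with $C$ independent of $k$ and $k_0$.
\end{proposition}

\begin{proof}
Let $\Lambda:=\vartheta(\eta_k-R_k+1)\,\chi_1(\gamma_{s_k})$. Where $\Lambda\ne0$, we have $\eta_k\le R_k$ and $\chi_2(\gamma_{s_k})=1$. Off $\mathcal B_k$, we have $A_k\Lambda=A_k$. Since $\nrm{D\Lambda}_2\le C$, Lemma \ref{lem:cost} gives
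\begin{equation}\label{eq:cutoff}
\nrm{Z_k\Lambda}_1+\nrm{Z_k'\Lambda}_1\le C2^{-k}.
\end{equation}
Both fields annihilate $A_k$ and $\varphi_{k+1}$, by Lemma \ref{lem:transplant}(1) and because they vanish at $s=\frac12$.

For the first claim, take
\[
F(r):=A_k\Lambda\,\Sigma_k([y^{r\tau_k}]).
\]
Then $F(0)=v_k$ and $F(1)=v_k'$ off $\mathcal B_k$. Because $\omega_1=0$, we have $L_{V_k}=\tau_k\partial_1$ on $Q_2$, and so $(\partial_r+L_{V_k})y^{r\tau_k}=0$ there. By \eqref{eq:choice2} and \eqref{eq:cutoff},
\[
\nrm{\partial_rF+Z_kF}_1\le\nrm{Z_k\Lambda}_1+C2^k4^{-k}\le C2^{-k}.
\]
With \eqref{eq:bad}, this proves the first claim.

For the second claim, take
\[
F(r):=A_k\Lambda\,\Sigma_k\big(e^{-\ii r\varphi_{k+1}}\tilde y_k\big).
\]
If $|\re y_{k+1}|\ge2^{-k-1}$, then $e^{-\ii\varphi_{k+1}}=\Sigma_{k+1}(y_{k+1})=\pm1$. Since $\Sigma$ is odd, it follows that $F(0)=v_k'$ and $F(1)=v_{k+1}$ off $\mathcal B_k\cup\mathcal B_{k+1}$. Next,
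\[
(\partial_r+Z_k')\big(e^{-\ii r\varphi_{k+1}}\tilde y_k\big)=\varphi_{k+1}e^{-\ii r\varphi_{k+1}}\big(Z_{V_k'}\tilde y_k-\ii\tilde y_k\big).
\]
By Lemma \ref{lem:model}(2) and \eqref{eq:kappa}, we have $\nrm{L_{V_k'}y^{\tau_k}-\ii y^{\tau_k}}_{L^2_\xi}\le C/(\tau_k\sqrt{N_k})$ on $Q_2$. Combining this with \eqref{eq:choice2} and \eqref{eq:cutoff}, we obtain
\[
\nrm{\partial_rF+Z_k'F}_1\le\nrm{Z_k'\Lambda}_1+C2^k\Big(4^{-k}+\frac1{\tau_k\sqrt{N_k}}\Big)\le C2^{-k}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
We apply Theorem \ref{thm:abstract} to the sequences
\[
(\mathsf Z_j)=(Z_{k_0},Z_{k_0}',Z_{k_0+1},Z_{k_0+1}',\dots),\qquad(\mathsf v_j)=(v_{k_0},v_{k_0}',v_{k_0+1},v_{k_0+1}',\dots).
\]
Lemma \ref{lem:cost} gives hypothesis (1). It also shows that the series \eqref{eq:b} converges in $C^\infty([0,1];\D^{2-}(H))$.

Off $\bigcup_{k\ge k_0}\mathcal B_k$, every $\mathsf v_j$ has modulus $\chi_0(\gamma_{1/2})$. Hence
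\[
\E[\mathsf v_j^2]\ge\E[\chi_0(\gamma_{1/2})^2]-C2^{-k_0}.
\]
The first term on the right is positive, since the heat kernel of $M$ is positive. By Proposition \ref{prop:transport}, the errors sum to at most $C2^{-k_0}$. So hypothesis (2) holds when $k_0$ is large.

Write $v_k=\chi_0(\gamma_{1/2})\hat v_k$, where $\hat v_k:=\Sigma_k(y_k)\prod_{k_0\le j<k}\Sigma_j(\tilde y_j)$. The function $\hat v_k$ is $\cF_{s_{k+1}}$-measurable. By the symmetry in Lemma \ref{lem:model}(3), $\E[\hat v_k\,|\,\cF_{s_k}]=0$. Thus $(\hat v_k)$ is a bounded orthogonal sequence in $L^2(W)$. It converges weakly to $0$, and hence so does $(v_k)$. This is hypothesis (3).
\end{proof}

\section{Proof of Theorem \ref{thm:main}(2)}\label{sec:auto}
So far only the first half of the path has been moved. We now use the second half as a clock.

Let $b$ and $\rho$ be as in Section \ref{sec:cascade}. Each $b_t$ is $\cF_{1/2}$-measurable and vanishes on $[\frac12,1]$. If $F$ is cylindrical, then so is $\E[F|\cF_{1/2}]$ by the Markov property, and $b_t\E[F|\cF_{1/2}]=\E[b_tF|\cF_{1/2}]$. Hence $\E[\rho_t|\cF_{1/2}]$ is again a weak solution. It is nonzero at $t=1$, because $\mathsf v_1$ is $\cF_{1/2}$-measurable. We may thus assume that $\rho$ is $\cF_{1/2}$-measurable. Extend $b$ by zero to all $t\in\R$, and put $\rho_t:=0$ for $t\le0$ and $\rho_t:=\rho_1$ for $t\ge1$.

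Fix a Morse function $f$ on $M$. Let $X_i:=\bar\zeta_iU_{a_i}^T\nabla f(\gamma_{a_i})$, $i=1,2$, be local fields based on disjoint closed subintervals of $(\frac12,1)$, with $\bar\zeta_i(a_i)=1$. Put
\[
T:=(\delta X_2)X_1-(\delta X_1)X_2,\qquad\Theta:=f(\gamma_{a_1}).
\]
By Lemma \ref{lem:stream}, $T$ is divergence-free, and
\begin{equation}\label{eq:clock}
T\Theta=(\delta X_2)\,|\nabla f(\gamma_{a_1})|^2.
\end{equation}

Let $\mathcal G:=\sigma(\gamma_s:s\ge\frac12)$. With $z:=U_{a_i}^T\nabla f(\gamma_{a_i})$, formula \eqref{eq:bismut} gives
\[
\delta X_i=\Big\langle z,\int\big(\dot{\bar\zeta}_i+\tfrac12\bar\zeta_i\Ric_s\big)\,\ud B_s\Big\rangle-\Delta f(\gamma_{a_i})+\sum_c\brk{q_{\bar\zeta_ie_c}(a_i)z,e_c}.
\]
This expression involves $U_s$ and $\ud B_s$ only for $s>\frac12$. It is unchanged when $(U,\ud B)$ is replaced by $(Ug,g^{-1}\ud B)$ with $g\in O(n)$. So it does not depend on the choice of frame at time $\frac12$, and it is $\mathcal G$-measurable. The same holds for the velocities $X_i\gamma_s$. Consequently $TF$ is $\mathcal G$-measurable whenever $F$ is a cylindrical function of times $s\ge\frac12$.

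For $c\in\R$ and $d>0$, let $\theta:=(\Theta-c)/d$ and
\[
\bar b:=T+(T\theta)\,b_\theta=T-\sum_j(T\theta)\,\beta_j(\theta)\,\mathsf Z_j.
\]
The factor $(T\theta)\beta_j(\theta)$ has norm $O(8^j)$ in every $\D^{2,p}$. Multiplying by it changes the bounds in the proof of Lemma \ref{lem:cost} only by exponential factors. Hence $\bar b\in\D^{2-}(H)$. Clearly $\bar b$ vanishes near $s=1$. We shall show that uniqueness fails for at least one pair $(c,d)$.

Since $\nabla f\ne0$ almost everywhere, the conditional law of $\theta$ given $\cF_{1/2}$ is absolutely continuous. So if $\rho'$ is a bounded $\cF_{1/2}$-measurable weak solution for $b$, we may define $\rho'_\theta\in L^\infty(W)$ by substituting $r=\theta$ in any jointly measurable version of $\rho'_r$.

\begin{lemma}\label{lem:stationary}
For every such $\rho'$ on $\R$ and every cylindrical $F$, we have $\E[\rho'_\theta\,\bar bF]=0$. In particular, taking $\rho'=1$, the field $\bar b$ is divergence-free.
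\end{lemma}

\begin{proof}
By approximation in $C^1$, we may assume that $F=F_1F_2$, where $F_1$ depends on times $s\le\frac12$ and $F_2$ on times $s\ge\frac12$. Then $\bar bF=F_1\,TF_2+(T\theta)F_2\,(b_rF_1)|_{r=\theta}$. Define
\[
G(r,x):=\E[\rho'_rF_1\,|\,\gamma_{1/2}=x],\qquad G_1(r,x):=\E[\rho'_r\,b_rF_1\,|\,\gamma_{1/2}=x].
\]
The $\sigma$-algebras $\cF_{1/2}$ and $\mathcal G$ are conditionally independent given $\gamma_{1/2}$. Therefore
\begin{equation}\label{eq:split}
\E[\rho'_\theta\,\bar bF]=\E\big[G(\theta,\gamma_{1/2})\,TF_2+G_1(\theta,\gamma_{1/2})\,(T\theta)F_2\big].
\end{equation}
Testing \eqref{eq:weak} with $F_1$ times a smooth function of $\gamma_{1/2}$ shows that $\partial_rG=G_1$ in the sense of distributions. If $G$ were smooth, the right side of \eqref{eq:split} would equal $\E[T(G(\theta,\gamma_{1/2})F_2)]$, which is $0$.

In general, $G$ is bounded and $|G_1(r,x)|\le\bar G(x):=\E[\sup_r|\rho'_rb_rF_1|\,|\,\gamma_{1/2}=x]$. By \eqref{eq:b}, $\bar G\in L^2(M)$. Regularize $G$ by convolution in $r$ and by the heat semigroup of $M$ in $x$. The regularizations and their $r$-derivatives converge locally in measure to $G$ and $G_1$. They are dominated, respectively, by $\nrm G_\infty$ and by heat regularizations of $\bar G$, which converge in $L^2(M)$. The law of $(\theta,\gamma_{1/2})$ is absolutely continuous, so we can pass to the limit. Hence \eqref{eq:split} vanishes.
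\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Suppose, for a contradiction, that bounded weak solutions for $\bar b$ on $[0,1]$ are unique for every pair $(c,d)$. Fix such a pair. By uniqueness and Lemma \ref{lem:exist}, the solution operators $\mathcal U_t$ are linear contractions of $L^\infty(W)$. They fix constants, so they preserve order. They also preserve the mean, as we see by taking $F=1$ in \eqref{eq:weak}.

By Lemma \ref{lem:stationary}, $\mathcal U_t\rho_\theta=\rho_\theta$, and hence $|\rho_\theta|\le\mathcal U_t|\rho_\theta|$. The two sides have the same mean, so they are equal. Thus $|\rho_\theta|$ is a stationary solution. In particular,
\[
\E\big[|\rho_\theta|\,TF\big]=0\quad\text{for every cylindrical function $F$ of times }s\ge\tfrac12.
\]
Letting $d\to0$ gives $\E[|\rho_1|1_{\{\Theta>c\}}TF]=0$ for every $c$. Integrating in $c$ over $(c_0,\infty)$, where $c_0<\min f$, and using conditional independence, we obtain
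\[
\E\big[u(\gamma_{1/2})(\Theta-c_0)\,TF\big]=0,\qquad\text{where }u(\gamma_{1/2}):=\E\big[|\rho_1|\,\big|\,\gamma_{1/2}\big].
\]

The fields $T$ and $X_2$ annihilate smooth functions of $\gamma_{1/2}$. By approximation, the bounded factor $u(\gamma_{1/2})$ may therefore be treated as a constant when we integrate by parts along them. It follows that $\E[u(\gamma_{1/2})(T\Theta)F]=0$ for all $F$ as above. Since $u(\gamma_{1/2})T\Theta$ is $\mathcal G$-measurable, it vanishes. By \eqref{eq:clock}, this means that $u(\gamma_{1/2})\,\delta X_2=0$ almost surely. But $\rho_1\ne0$, so
\[
\E\big[u(\gamma_{1/2})\,(\delta X_2)\,f(\gamma_{a_2})\big]=\E\big[u(\gamma_{1/2})\,|\nabla f(\gamma_{a_2})|^2\big]>0.
\]
This is a contradiction. Hence, for some $(c,d)$, two different bounded weak solutions have the same initial datum. Their difference is the required solution.
\end{proof}

\appendix
\section{Calculus of smooth functionals on $W$}\label{app:calculus}
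We prove Proposition \ref{prop:calculus}. We use the following standard facts about $\cS$, for which see \cite{Nu}.
\begin{itemize}
\item Polynomials in the variables $B_s$ are dense in $\cS$, and $s\mapsto U_s$ is continuous into $\cS$.
\item For adapted $G$ and $p\ge2$, we have $\nrm{\int G\,\ud B}_{m,p}\le C(\int\nrm{G_s}_{m,p}^2\,\ud s)^{1/2}$.
\item By Meyer's inequalities, the Skorokhod integral is bounded from $\nrm{\cdot}_{m+1,p}$ to $\nrm{\cdot}_{m,p}$.
\end{itemize}
These facts also hold for Hilbert-valued functionals.

The geometric input is the formula for the differential of the development map; see \cite{Bi,D92,CM,D99} and \cite[Theorem 7.28]{D04}. Denote the right side of \eqref{eq:intertwine} by $\widetilde D_hF$. This is the derivative of $F\in\cS$ along the variation
\[
\int_0^\cdot\big(\dot h+\tfrac12\Ric\,h\big)\,\ud s-\int_0^\cdot q_h\,\ud B
\]
of $B$, and the cited formula states that \eqref{eq:bismut} holds with $\widetilde D_h$ in place of $D_h$. The operator $\widetilde D_h$ obeys the chain rule because $q_h(s)$ is antisymmetric. So $\widetilde D=D$ on cylindrical functions. Taking expectations in \eqref{eq:intertwine} gives $\E[\widetilde D_hF]=\E[F\delta h]$, from which the formula $\E[XF]=\E[F\delta X]$ follows by the product rule. It remains to prove the estimates and the density statement.

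The evaluation $h\mapsto h_s$ has Hilbert-Schmidt norm at most $\sqrt n$. Thus $q(s)$ is the sum of an It\^o integral and a Lebesgue integral whose integrands are bounded in $\cS(H\otimes\mathfrak{so}(n))$. This gives \eqref{eq:q}. By Kolmogorov's criterion, $\sup_s|\partial^mq(s)|$ belongs to every $L^p$, for every $m$. H\"older's and Meyer's inequalities now give $\nrm{\widetilde DF}_{m,p}\le C\nrm F_{m+2,2p}$.

Let $\mathcal C$ be the closure of the cylindrical functions in $\cS$. It is a closed algebra containing the coordinates of each $\gamma_s$. If $G$ is adapted and continuous with values in $\mathcal C$, then $\int G\,\ud s$ and $\int G\,\ud\gamma$ are limits in $\cS$ of Riemann sums, so they belong to $\mathcal C$. Let $\Pi(x)$ be the orthogonal projection onto $T_xM$. The frame solves $\ud U=(\circ\,\ud\Pi(\gamma))U$. In It\^o form this is a linear equation
\[
\ud U=\Pi'(\gamma)(\ud\gamma)\,U+\Xi(\gamma)\,U\,\ud s
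\]
with $\Xi$ smooth. Its Picard iterates have entries in $\mathcal C$. They converge in every norm $\nrm{\cdot}_{m,p}$, by induction on $m$: the coefficients multiplying the $m$-th derivative of an iterate are bounded, and all other terms involve fewer derivatives of it. Hence the entries of $U_s$ lie in $\mathcal C$, and then so do those of $B_s=\int_0^sU^T\ud\gamma$. Therefore $\mathcal C=\cS$.

Since $\widetilde D$ is continuous, it follows that $\cS(\cK)\subset\D^{1,p}(\cK)$ and that $D=\widetilde D$ on $\cS(\cK)$. Applying this to $DF\in\cS(H\otimes\cK)$ gives $\cS(\cK)\subset\D^{2,p}(\cK)$. \qed

\section{Pinned paths and loops}\label{app:loops}
Let $o'\in M$, and let $\mu'$ be the law of the Brownian bridge from $o$ to $o'$ on $[0,2]$. Other durations reduce to this one by rescaling the metric, and $o'=o$ gives the based loop space. The gradient, the Sobolev spaces and weak solutions are defined as before, with $H$ replaced by the space $H_0$ of Cameron-Martin paths on $[0,2]$ vanishing at both ends.

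\begin{proposition}
If $M$ is not flat, there is a time-independent field in $\D^{2-}(H_0)$, divergence-free for $\mu'$, whose continuity equation has a nonzero bounded weak solution starting from zero.
\end{proposition}

\begin{proof}
Take $\bar b$ and $\rho$ from Theorem \ref{thm:main}(2), and regard them as functions of $\gamma|_{[0,1]}$. Extend the values of $\bar b$ by zero to $[0,2]$. Let $p_s$ denote the heat kernel. Under $\mu'$, the law of $\gamma|_{[0,1]}$ has density $p_1(\gamma_1,o')/p_2(o,o')$ with respect to $\mu$, and this density is bounded above and below. For a cylindrical function of times $s\le1$, the gradient on the pinned space is the image of $DF$ under a fixed contraction $H\to H_0$. So the spaces $\D^{j,p}$ for $\mu$ embed continuously in those for $\mu'$. The bounds of Section \ref{sec:auto} then give $\bar b\in\D^{2-}(H_0)$.

Let $F$ be cylindrical on $[0,2]$. Integrating out the times $s>1$ against the heat kernels gives a cylindrical function $\hat F$ on $[0,1]$ such that $\int GF\,\ud\mu'=\E[G\hat F]$ for all bounded $\cF_1$-measurable $G$. Since $\bar b$ does not move $\gamma_s$ for $s\ge1$, we also have $\int G\,\bar bF\,\ud\mu'=\E[G\,\bar b\hat F]$. Taking $G=1$ shows that $\bar b$ is divergence-free for $\mu'$. Taking $G=\rho_t$ shows that $\rho$ is a weak solution.
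\end{proof}

\end{document}
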